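\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{conventions}{Conventions and Notations}
\newtheorem*{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\CM}{\operatorname{CM}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Mat}{\operatorname{Mat}}
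\newcommand{\m}{\mathfrak m}
\newcommand{\rr}{\mathfrak r}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ab}{\langle a,b\rangle}
\newcommand{\ov}{\overline}
\setlist[enumerate]{label=\textnormal{(\arabic*)}}

\title{The Tame--Wild Dichotomy for Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every order over a complete regular local ring with algebraically closed residue field is either Cohen--Macaulay tame or Cohen--Macaulay wild, and not both. The base ring may have mixed characteristic and any Krull dimension, and the order need not be an isolated singularity. In the tame case, the indecomposable Cohen--Macaulay modules lie in countably many one-parameter families, and for isolated singularities finitely many families of each rank suffice. In particular, the dichotomy holds for lattices over $p$-adic orders with algebraically closed residue field. The proof uses endomorphism rings of generic modules in place of a reduction algorithm for matrix problems.
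\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}

\subsubsection{Orders and finite dimensional algebras}
Let $(R,\m,k)$ be a complete regular local ring. An \textit{$R$-order} is an $R$-algebra $\Lambda$ which is finitely generated and free as an $R$-module, and $\CM\Lambda$ is the category of $\Lambda$-modules with the same property. This setting includes modules over finite dimensional algebras, $p$-adic integral representations of finite groups, and maximal Cohen--Macaulay modules over singularities.

Some orders can be studied through a finite dimensional algebra. Ringel and Roggenkamp \cite{RR} reduced the Cohen--Macaulay modules over a B\"ackstr\"om order to the modules over a hereditary algebra. Wei \cite{Wei} refined this to an equivalence of stable categories, and realized the singularity category of such an order by an algebra with radical square zero. No such reduction is available for a general order, so one asks which of the basic theorems on finite dimensional algebras remain true without it. We answer this question for the tame--wild dichotomy.

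\subsubsection{Tame and wild}
Drozd \cite{Dro} proved that a finite dimensional algebra over an algebraically closed field is either tame or wild; see also \cite{CB88}. That is, either its indecomposable modules come in families with at most one parameter, or their classification contains that of pairs of matrices up to simultaneous conjugation. Drozd and Greuel \cite{DG} extended this to Cohen--Macaulay algebras of Krull dimension one over an algebraically closed field, such as reduced curve singularities. Both proofs pass to a matrix problem over $k$ and apply a reduction algorithm.

As far as we know, beyond these cases the literature establishes the dichotomy only for particular classes, by determining their representation type. In mixed characteristic, where $\CM\Lambda$ is not linear over a field, there are results on B\"ackstr\"om orders \cite{RR} and group rings \cite{Die}. In higher dimension there are results on minimally elliptic surface singularities \cite{DGK}, normal Gorenstein surface singularities \cite{FR}, and graded modules over projective varieties \cite{FP}. For tame non-isolated singularities, see \cite{BD}.

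\subsection{Main Results}

\subsubsection{The dichotomy}
Assume that $k$ is algebraically closed. Let $W\subseteq R$ be a coefficient field if $R$ contains a field, and the ring of Witt vectors of $k$ otherwise. Let $O$ be an algebraically closed extension field of $k$, or the coordinate ring of a smooth connected affine curve over $k$. In equal characteristic put $W_O=O$. In mixed characteristic let $W_O$ be the ring of Witt vectors of the perfection of $O$. Let $R_O$ be the $\m$-adic completion of $R\otimes_WW_O$, and put $\Lambda_O=\Lambda\otimes_RR_O$. These rings are functorial in $O$. For example, if $R=k[\![x_1,\dots,x_d]\!]$, then $R_O=O[\![x_1,\dots,x_d]\!]$.

A \textit{one-parameter family} is a $\Lambda_O$-module which is free of finite rank over $R_O$, where $O$ is a curve as above or $O=k$. Each $k$-algebra homomorphism from $O$ to an algebraically closed field $L$ gives a \textit{fibre} in $\CM\Lambda_L$.

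\begin{definition}\label{def:main}
Let $\Lambda$ be an $R$-order, and let $L$ range over the algebraically closed extension fields of $k$.
\begin{enumerate}
\item $\Lambda$ is \textit{tame} if there is a countable set of one-parameter families such that, for every $L$, each indecomposable object of $\CM\Lambda_L$ is isomorphic to a fibre of one of them.
\item $\Lambda$ is \textit{wild} if there is an $R$-algebra homomorphism $\Lambda\to\Mat_n(R\ab)$ with the following property for every $L$. For a $W_L\ab$-module $V$ which is free of finite rank over $W_L$, put
\[
\mathbb X(V)=(R_L\otimes_{W_L}V)^n\in\CM\Lambda_L,\qquad \ov V=L\otimes_{W_L}V.
\]
Then $\mathbb X(V)\simeq\mathbb X(V')$ if and only if $\ov V\simeq\ov{V'}$, and $\mathbb X(V)$ is indecomposable if and only if $\ov V$ is.
\end{enumerate}
\end{definition}

We do not separate finite type from tame type. In equal characteristic, (2) asks for a representation embedding of the finite dimensional $k\ab$-modules which persists under field extensions. In mixed characteristic, it also requires that $\mathbb X(V)$ be independent of how the pair of matrices is lifted to $W_L$.

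\begin{theorem}[=Theorems \ref{thm:main} and \ref{thm:isolated}]\label{thm:intro}
Let $R$ be a complete regular local ring with algebraically closed residue field, and let $\Lambda$ be an $R$-order.
\begin{enumerate}
\item $\Lambda$ is either tame or wild, and not both.
\item If $\Lambda$ is a tame isolated singularity, then finitely many one-parameter families of each rank suffice.
\end{enumerate}
\end{theorem}

Here $\Lambda$ is an \textit{isolated singularity} if $\operatorname{gl.dim}\Lambda_{\mathfrak p}=\dim R_{\mathfrak p}$ for all primes $\mathfrak p\neq\m$. Thus (2) applies to every order in a semisimple algebra over the fraction field of a discrete valuation ring $R$, for instance to blocks of finite groups. Without this hypothesis, infinitely many families may be needed; see Example \ref{ex:countable}.

By Cohen's structure theorem, Theorem \ref{thm:intro} applies to every complete Cohen--Macaulay local ring with algebraically closed residue field, provided that it contains a field or that the residue characteristic is a non-zero-divisor. For $R=k$ we recover Drozd's theorem, except for the rationality of the parameter curves. Rationality fails in dimension two, as cones over elliptic curves show \cite{DGK}.

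\subsubsection{Algebraicity of modules over tame orders}
Elkik \cite{Elk} showed that modules over the completion of a henselian local ring descend if they are locally free on the punctured spectrum. For tame orders, our proof gives descent with no condition on the punctured spectrum.

\begin{corollary}[=Corollary \ref{cor:algebraic}]
Let $R_0$ be an excellent henselian local ring with completion $R$, and let $\Lambda_0$ be an $R_0$-algebra which is free of finite rank. If $\Lambda=\Lambda_0\otimes_{R_0}R$ is tame, then every object of $\CM\Lambda$ is the completion of a finitely generated $\Lambda_0$-module.
\end{corollary}

\subsubsection{The method}
We take a module $M$ defined over an extension field $K$ of $k$ and study the ring $E=\End_\Lambda(M)$ of endomorphisms which need not respect the new scalars. The key result, Theorem \ref{thm:criterion}, concerns subquotients of the $E$-modules $(M/\m^jM)^r$: if one of them has a transcendental endomorphism and is not semisimple, then $\Lambda$ is wild. If this never happens, then two independent parameters cannot occur, and the obstructions to splitting $M$ into one-parameter pieces vanish.

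The use of $E$ comes from Crawley-Boevey's theory of generic modules \cite{CB91,CB92}. In \cite{CB91}, the structure of $E$ for tame algebras is deduced from the reduction algorithm; we argue in the opposite direction. The use of Jordan blocks of different sizes in Theorem \ref{thm:criterion} follows Drozd's treatment of minimal wild matrix problems \cite{Dro}.

Section \ref{sec:prelim} collects the commutative algebra that we need. Section \ref{sec:wild} proves the criterion for wildness, and Section \ref{sec:main} proves the main results. Section \ref{sec:examples} gives examples.

\begin{conventions}
Throughout, $k$ is algebraically closed, $x_1,\dots,x_d$ is a regular system of parameters of $R$, and $\Lambda$ is an $R$-order. Modules are left modules unless stated otherwise, and need not be finitely generated. For an $R$-module $X$ we write $\ov X=X/\m X$. The letter $L$ always denotes an algebraically closed extension field of $k$. In mixed characteristic, $p=\operatorname{char}k$ and $[\alpha]\in W_L$ is the Teichm\"uller representative of $\alpha\in L$. In equal characteristic we put $p=0$ and $[\alpha]=\alpha$. A \textit{curve field} is a finitely generated extension of $k$ of transcendence degree at most one.
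\end{conventions}

\section{Preliminaries}\label{sec:prelim}

\subsection{Extensions of the Residue Field}
Let $K$ be any extension field of $k$. Put $W_K=K$ in equal characteristic, and let $W_K$ be a Cohen ring of $K$ in mixed characteristic. Define $R_K$ and $\Lambda_K$ as in the introduction. Then $R_K$ is a complete regular local ring, flat over $R$, with maximal ideal $\m R_K$ and residue field $K$. We call the objects of $\CM\Lambda_K$ \textit{$K$-lattices}.

\begin{lemma}\label{lem:smooth}
The following statements hold.
\begin{enumerate}
\item If $A$ is an $\m$-adically complete commutative $R$-algebra, then every $k$-algebra homomorphism $K\to\ov A$ lifts to an $R$-algebra homomorphism $R_K\to A$.
\item Let $R_0\to R$ be a regular homomorphism of noetherian rings. Every solution in $R_K$ of a finite system of polynomial equations over $R_0$ is the image of a solution in a smooth $R_0$-algebra $S$ under an $R_0$-algebra homomorphism $S\to R_K$.
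\item A finite system of polynomial equations over $R$ which is solvable in $R_K$ is solvable in $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $K/k$ is separable, $R\to R_K$ is formally smooth for the $\m$-adic topologies \cite[\S28]{Mat}. This gives (1). A formally smooth local homomorphism of complete noetherian local rings is regular \cite{And}, and a regular homomorphism of noetherian rings is a filtered colimit of smooth ones \cite{Pop}. This gives (2). For (3), apply (2) with $R_0=R$. Then $\ov S\ne0$ has a $k$-point, which lifts to an $R$-point of $S$.
\end{proof}

Let $Z$ be a curve field. The ring $K\otimes_kZ$ is either a field or a Dedekind domain, and its quotients by non-zero ideals are finite dimensional over $K$. Indeed, if $Z\neq k$, it is a localization of the coordinate ring of a smooth connected curve over $K$. In particular $\Ext^2_{Z\otimes_kZ}(Z,-)=0$, that is, $Z$ is quasi-free in the sense of \cite{CQ}. This gives a noncommutative lifting property.

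\begin{lemma}\label{lem:lift}
Let $Z$ be a curve field.
\begin{enumerate}
\item Let $A$ be an $R$-algebra, complete and separated for a chain of ideals $A_1\supseteq A_2\supseteq\cdots$ with $\m A\subseteq A_1$ and $A_1A_i+A_iA_1\subseteq A_{i+1}$. Every $k$-algebra homomorphism $Z\to A/A_1$ lifts to an $R$-algebra homomorphism $R_Z\to A$.
\item Let $U$ be an $R$-central $R_Z$-bimodule, complete and separated for a chain of subbimodules $U=U_0\supseteq U_1\supseteq\cdots$ with $\m U_i\subseteq U_{i+1}$. Every $k$-derivation $Z\to U/U_1$ lifts to an $R$-derivation $R_Z\to U$.
\end{enumerate}
\end{lemma}
\begin{proof}
We lift one step at a time. Since $R_Z/\m^{i+1}R_Z$ is free over $R/\m^{i+1}$, a homomorphism $R_Z\to A/A_i$ has an $R$-linear lift to $A/A_{i+1}$. Its failure to be multiplicative is a Hochschild $2$-cocycle of the $k$-algebra $Z$ with values in $A_i/A_{i+1}$. This cocycle is a coboundary, so the lift can be corrected. The proof of (2) is the same, with the Leibniz rule in place of multiplicativity.
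\end{proof}

\subsection{Pro-free Modules}\label{subsec:profree}
An $R$-module $X$ is \textit{pro-free} if it is $\m$-adically complete and each $X/\m^jX$ is free over $R/\m^j$. Equivalently, $X$ is the completion of a free module. Direct summands and direct products of pro-free modules are pro-free. A map between pro-free modules is invertible if and only if it is invertible modulo $\m$. Hence an $R_K$-module $N$ which is pro-free over $R$ is pro-free over $R_K$, since any lift of a $K$-basis of $\ov N$ is a topological basis.

For a $K$-lattice $M$ and a pro-free $R_K$-module $N$, put
\[
M(N)=M\otimes_{R_K}N.
\]
As a $\Lambda$-module, this is a completed direct sum of copies of $M$. After choosing topological bases, a $\Lambda$-homomorphism $f:M(N)\to M(N')$ is therefore a matrix with entries in $E=\End_\Lambda(M)$. Note that $R_K$ acts on $M$ through $E$. So if $Y$ is a subquotient of the $E$-module $\ov M$, then $Y$ is a $K$-vector space and $f$ induces a map
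\begin{equation}\label{eq:induced}
Y\otimes_K\ov N\longrightarrow Y\otimes_K\ov{N'}
\end{equation}
which commutes with $\End_E(Y)$.

\subsection{Varieties of Modules}\label{subsec:varieties}
For each $j\geq1$ there is a ring variety over $k$, with an affine space as underlying variety, whose ring of $L$-points is $R_L/\m^jR_L$. This is clear in equal characteristic, and is due to Greenberg \cite{Gre} in mixed characteristic. We use only topology and dimension, so we do not distinguish a variety from its perfection.

Fix a rank $n$. The $R$-algebra homomorphisms $\Lambda\to\Mat_n(R_L/\m^jR_L)$ are the $L$-points of an affine algebraic set $\Rep_j$, and the reduction maps $\Rep_{j+1}\to\Rep_j$ are morphisms. The connected algebraic group $\mathbf G_j=\mathrm{GL}_n(R/\m^j)$ acts on $\Rep_j$, and its orbits are the isomorphism classes.

A submodule of length $l$ of $(R_L/\m^jR_L)^r$ is irreducible of dimension $l$. Indeed, it is the bijective image of $L^l$ under $(\alpha_i)\mapsto\sum[\alpha_i]v_i$, where the $v_i$ are adapted to a composition series. Hence the dimension of an orbit is determined by the length of the corresponding endomorphism ring. The next lemma will keep these lengths constant.

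\begin{lemma}[{\cite[\S3]{CdJ}}]\label{lem:perturb}
Let $F_2\xrightarrow{\eta}F_1\xrightarrow{\partial}F_0$ be an exact sequence of finitely generated free $R$-modules. There is an integer $c$ with the following property. If $F_2\otimes R_L\xrightarrow{\eta'}F_1\otimes R_L\xrightarrow{\partial'}F_0\otimes R_L$ is a complex congruent to the given one modulo $\m^{c+1}$, then $\Coker\partial'$ and $(\Coker\partial)\otimes R_L$ have isomorphic associated graded modules.
\end{lemma}

One takes for $c$ a common Artin--Rees constant of $\eta$ and $\partial$. It remains one after the flat extension $R\to R_L$, so it does not depend on $L$.

We also need a version of Maranda's theorem for families; compare \cite[Chapter 6]{Yos}.

\begin{lemma}\label{lem:Maranda}
Let $\Lambda$ be an isolated singularity, $S$ a smooth $R$-algebra, and $\mathcal M$ a $\Lambda\otimes_RS$-module which is free of finite rank over $S$. There is an integer $j$ with the following property. If $M=\mathcal M\otimes_SR_L$ for some $R$-algebra homomorphism $S\to R_L$, and $M'$ is an $L$-lattice with $M/\m^jM\simeq M'/\m^jM'$, then $M\simeq M'$.
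\end{lemma}
\begin{proof}
Localize at a prime $\mathfrak p\ne\m$ of $R$. Since $S$ has a finite projective resolution over $S\otimes_RS$, the module $\mathcal M_{\mathfrak p}$ has a finite resolution by summands of sums of copies of $\mathcal M_{\mathfrak p}\otimes_RS$. So it has finite projective dimension over $\Lambda_{\mathfrak p}\otimes_RS$. Moreover, $\Hom_R(\Lambda,R)_{\mathfrak p}$ is a projective right $\Lambda_{\mathfrak p}$-module, so by duality $\Lambda_{\mathfrak p}$ is a summand of a sum of copies of the left module $\Hom_R(\Lambda,R)_{\mathfrak p}$. As $\mathcal M$ is $S$-free, this gives $\Ext^{>0}(\mathcal M_{\mathfrak p},\Lambda_{\mathfrak p}\otimes_RS)=0$. Hence $\mathcal M_{\mathfrak p}$ is projective.

It follows that for some $c\geq1$ each $x_i^c\cdot\mathrm{id}_{\mathcal M}$ factors through a projective module. Thus $x_i^c$ annihilates $\Ext^1_{\Lambda_L}(M,-)$. Choose $j\geq 1$ with $\m^j\subseteq(x_1^{2c},\dots,x_d^{2c})$, and put $M_i'=M'/(x_1^{2c},\dots,x_i^{2c})M'$. The obstruction to lifting a map $f_i:M\to M_i'$ to $M'_{i-1}$ lies in $\Ext^1(M,M'_{i-1})$. The obstruction to lifting its reduction modulo $x_i^c$ is $x_i^c$ times this class, hence zero. So there is $f_{i-1}:M\to M'_{i-1}$ which agrees with $f_i$ modulo $\m$. Starting from the given isomorphism, we obtain an isomorphism $f_0:M\to M'$.
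\end{proof}

\section{A Criterion for Wildness}\label{sec:wild}

\subsection{Triangular Families}
In this subsection we introduce a form of wildness which does not depend on the residue field.

\begin{definition}
Let $\rho:\Lambda\to\Mat_n(R_K\ab)$ be an $R$-algebra homomorphism with $n\geq1$. For an $R_K\ab$-module $V$ which is pro-free over $R_K$, let $X(V)$ be the $\Lambda_K$-module $V^n$. We call $\rho$ a \textit{triangular family over $K$} if, for all such $V$ and $V'$, every $\Lambda_K$-homomorphism $f:X(V)\to X(V')$ reduces modulo $\m$ to an upper triangular matrix whose diagonal entries are all equal to one $K\ab$-linear map $\varphi(f):\ov V\to\ov{V'}$.
\end{definition}

In this case $\varphi$ is a functor, and $f$ is invertible if and only if $\varphi(f)$ is.

\begin{proposition}\label{prop:descent}
If $\Lambda$ has a triangular family over some extension field of $k$, then it has one over $k$. A triangular family over $k$ remains triangular over every extension field.
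\end{proposition}
\begin{proof}
Let $A=R_K\ab$ and let $\rho:\Lambda\to\Mat_n(A)$ be a homomorphism. Let $P$ be the free $R_K$-central $A$-bimodule on symbols $\mathsf f_{il}$, where $1\le i,l\le n$. Let $P_0$ be the subbimodule generated by the entries of $\rho(\lambda)\mathsf f-\mathsf f\rho(\lambda)$, where $\lambda$ runs over an $R$-basis of $\Lambda$. An element $\ell\in P$ can be evaluated at any $R_K$-linear map $f:V^n\to V'^n$, giving $\ell(f):V\to V'$. The family $\rho$ is triangular exactly when $\ell(f)V\subseteq\m V'$ for all homomorphisms $f$ and all $\ell$ in the finite list
\[
\mathsf f_{il}\ (i>l),\qquad \mathsf f_{ii}-\mathsf f_{11},\qquad a\mathsf f_{11}-\mathsf f_{11}a,\qquad b\mathsf f_{11}-\mathsf f_{11}b.
\]
We claim that, for each $\ell$, this holds if and only if
\begin{equation}\label{eq:certificate}
(x_1\cdots x_d)^{j-1}\ell\in P_0+(x_1^j,\dots,x_d^j)P\qquad\text{for some }j\geq1.
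\end{equation}

Sufficiency follows by evaluation, since $V'/(x_1^j,\dots,x_d^j)V'$ is free over $R/(x_1^j,\dots,x_d^j)$. Conversely, suppose that \eqref{eq:certificate} fails. The injective hull of the $R_K$-module $K$ is $I=\varinjlim R_K/(x_1^j,\dots,x_d^j)$. If $\iota$ generates its socle, then $\ell\otimes\iota\neq0$ in $(P/P_0)\otimes_{R_K}I$. Some linear map to $I$ does not vanish on this element. As $\End(I)=R_K$, we obtain an $R_K$-linear map $\mu:P/P_0\to R_K$ such that $\mu(\ell)$ is a unit.

Let $V$ be the completion of $A$, let $V'=\Hom_{R_K}(A,R_K)$, and define $f_{il}(\alpha)(\beta)=\mu(\beta\mathsf f_{il}\alpha)$ for $\alpha,\beta\in A$. Then $\ell'(f)(\alpha)(\beta)=\mu(\beta\ell'\alpha)$ for all $\ell'\in P$. So $f$ is a homomorphism and $\ell(f)V\not\subseteq\m V'$. This proves the claim.

Condition \eqref{eq:certificate} is preserved by extension of scalars, which gives the second assertion. For the first, regard the finitely many coefficients of $\rho$ and of expressions witnessing \eqref{eq:certificate} as unknowns. They solve a finite system of polynomial equations over $R$, every solution of which gives a triangular family. Now apply Lemma \ref{lem:smooth}(3).
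\end{proof}

We may therefore say that $\Lambda$ \textit{has a triangular family} without naming the field. In mixed characteristic the module $X(V)$ may depend on more than $\ov V$. The next proof removes this dependence.

\begin{proposition}\label{prop:wild}
If $\Lambda$ has a triangular family, then $\Lambda$ is wild. Moreover, the modules $\mathbb X(V)$ can be chosen so that the full subcategory which they form has a full, dense and isomorphism-reflecting functor to the category of finite dimensional $L\ab$-modules, sending $\mathbb X(V)$ to $\ov V$.
\end{proposition}
\begin{proof}
Let $V$ be as in Definition \ref{def:main}(2). Writing $E_{il}$ for matrix units, consider the following operators on $(R_L\otimes V)^5$:
\begin{gather*}
y_1=E_{15},\qquad y_2=E_{25},\qquad y_3=E_{35},\qquad y_4=E_{55},\\
y_5=p(E_{11}+E_{22}+E_{33})+E_{14}+aE_{24}+bE_{34}.
\end{gather*}
We encode them by two operators in the standard way. On the sum $\Phi(V)$ of five copies of $(R_L\otimes V)^5$, the first operator is block diagonal, with scalar blocks from $R$ which are distinct modulo $\m$. The second has $y_1,\dots,y_5$ on the diagonal and identity blocks just above it. Both over $R_L$ and modulo $\m$, the homomorphisms $\Phi(V)\to\Phi(V')$ are then the maps $\operatorname{diag}(g,\dots,g)$ where $g$ commutes with all $y_i$.

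Take a triangular family over $k$ and put $\mathbb X(V)=X(\Phi(V))$. This has the form required in Definition \ref{def:main}. A homomorphism $f:\mathbb X(V)\to\mathbb X(V')$ gives, through $\varphi(f)$, a map $g:\ov V^5\to\ov{V'}^5$ commuting with the $y_i$. Put $\psi(f)=g_{55}$. Commutation with $y_1,\dots,y_4$ shows that $g$ acts diagonally as $\psi(f)$ on the summands numbered $1,2,3,5$, and that $g_{54}=0$. Commutation with $y_5$ then shows that $g_{44}=\psi(f)$ and that $\psi(f)$ commutes with $a$ and $b$. So $\psi$ is a functor, and $f$ is invertible if and only if $\psi(f)$ is.

Clearly $\psi$ is dense. To see that it is full, lift a homomorphism $\ov V\to\ov{V'}$ to a $W_L$-linear map $h$. Write $ha-ah=ph_1$ and $hb-bh=ph_2$. Then $h\cdot1+h_1E_{24}+h_2E_{34}$ commutes with all $y_i$ over $R_L$, and induces the required homomorphism. A full functor which reflects isomorphisms detects both isomorphism classes and local endomorphism rings, so $\Lambda$ is wild.
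\end{proof}

\subsection{Endomorphism Rings of Lattices}\label{subsec:end}
Let $M$ be a $K$-lattice of rank $n$ and let $E=\End_\Lambda(M)$. The $E$-module $\ov M$ has finite length, because its submodules are $K$-subspaces. Let $S_i$ run over its composition factors up to isomorphism. These are also the composition factors of each $M/\m^jM$. Put
\[
D_i=\End_E(S_i),\qquad J=\bigcap_i\operatorname{Ann}_E(S_i).
\]
The ring $E$ is complete for the ideals $E_{(j)}=\Hom_\Lambda(M,\m^jM)$, and $J^{nj}\subseteq E_{(j)}\subseteq J$. Hence it is also complete for the closures $J_l=\bigcap_j(J^l+E_{(j)})$, and idempotents lift modulo $J$.

We also give $E$ the topology of pointwise $\m$-adic convergence. Evaluation on a topological $R$-basis identifies $E$ with a closed $R_K$-submodule of a product of copies of $M$. So $E$ is an inverse limit of $R_K$-modules of finite length, and in particular it is linearly compact. The following lemma adapts the structure theory of endofinite modules \cite{CB92}.

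\begin{lemma}\label{lem:end}
The following statements hold.
\begin{enumerate}
\item $E/J\simeq\prod_i\End_{D_i}(S_i)$. Hence there are orthogonal idempotents $e_i\in E$ such that $e_iS_l=0$ for $l\ne i$ and $\dim_{D_i}e_iS_i=1$.
\item A subquotient of the $E$-module $(M/\m^jM)^r$ is semisimple if and only if $J$ annihilates it.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $E\to\prod_i\End_{D_i}(S_i)$ is continuous for pointwise convergence. Its image is dense by Jacobson's density theorem and closed by linear compactness. Lifting projections of rank one gives the $e_i$. For (2), note that $S_i\simeq(E/J)e_i$ is projective over $E/J$.
\end{proof}

We call $M$ \textit{narrow} if every $D_i$ is a curve field. We then write $Z_i=D_i$ and $G_i=e_iM$. The ring $\End_\Lambda(G_i)=e_iEe_i$ is local with residue field $Z_i$. By Lemma \ref{lem:lift}(1), we can fix a homomorphism $R_{Z_i}\to e_iEe_i$ lifting the identity of $Z_i$. It makes $G_i$ a $Z_i$-lattice, since $G_i$ is pro-free and $\ov{G_i}$ has a finite filtration with factors $e_iS_i$.

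\begin{lemma}\label{lem:narrow}
The following statements hold.
\begin{enumerate}
\item Let $K$ be finitely generated over $k$. If the centre of each $D_i$ has transcendence degree at most one, then $M$ is narrow. This is always the case if $K$ is a curve field.
\item If $M$ is narrow, then so is the $L$-lattice $M(R_L)$, for any $R$-algebra homomorphism $R_K\to R_L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The division ring $D_i\subseteq\End_K(S_i)$ satisfies a polynomial identity, so it is finite over its centre $Z$ by Kaplansky's theorem. The commutative finite dimensional $K$-algebra generated by $Z$ maps onto a finite extension of $K$, in which $Z$ embeds. Hence $Z$ is finitely generated over $k$, of transcendence degree at most that of $K$. If $Z$ is a curve field, then $D_i=Z$ by Tsen's theorem.

(2) Let $S'$ be a composition factor of $\ov{M(R_L)}$ over $E'=\End_\Lambda(M(R_L))$. Since $\ov{M(R_L)}$ is a direct sum of copies of $\ov M$, the projection $e\in E'$ onto some copy of $M$ satisfies $eS'\neq0$. Then $eS'$ is a composition factor $S_i$ of $\ov M$ over $eE'e=E$. Restriction embeds the division $k$-algebra $\End_{E'}(S')$ in $D_i$, so it is a curve field.
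\end{proof}

\subsection{The Criterion}

\begin{theorem}\label{thm:criterion}
Let $M$ be a narrow $K$-lattice and $E=\End_\Lambda(M)$. Let $Y$ be a subquotient of the $E$-module $(M/\m^jM)^r$. Assume that there is $z\in\End_E(Y)$ such that $z-\lambda$ is invertible for all $\lambda\in R$. If $Y$ is not semisimple, then $\Lambda$ has a triangular family.
\end{theorem}

\begin{proof}
\textit{Step 1: a quotient ring with square zero radical.}
Replace $Y$ by a $z$-stable subquotient of minimal length among those which are not semisimple. Let $Y'$ be an isotypic component of its socle. By minimality, $Y''=Y/Y'$ is semisimple. It is also isotypic, since otherwise $Y$ would be a sum of proper $z$-stable submodules, all of them semisimple.

Denote by $S_1$ and $S_2$ the simple modules occurring in $Y''$ and $Y'$ respectively, where the labels $1$ and $2$ may denote the same index. If they do, put $e=e_1$, $Z=Z_1$ and $R_Z=R_{Z_1}$. Otherwise put $e=e_1+e_2$, $Z=Z_1\times Z_2$ and $R_Z=R_{Z_1}\times R_{Z_2}$. Let
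\[
G=eM,\qquad E'=eEe=\End_\Lambda(G),\qquad J'=eJe,
\]
so that $E'/J'=Z$. By Lemma \ref{lem:end}(2), $JY$ is a non-zero submodule of $Y'$. Since $Y=EeY+Y'$, we have $JY=JeY$. Therefore $J'eY=eJY\neq0$.

The spaces $eY''$ and $eY'$ are finite dimensional over $Z_1$ and $Z_2$ respectively, and $z$ acts on them with no eigenvalue in $k$. Hence $Z_1$ and $Z_2$ have transcendence degree one, and both spaces are vector spaces over $k(z)$. They are finite dimensional over $k(z)$, because their composition factors over $Z_i[z]$ are curve fields in which $z$ is transcendental.

Thus the image of $J'$ in $\Hom_{k(z)}(eY'',eY')$ is a non-zero $Z_2\otimes_kZ_1$-module of finite dimension over $Z_2$. Choose a simple quotient $\rr$ of it, and identify $\rr$ with a residue field $F$ of $Z_2\otimes_kZ_1$. This is a curve field, finite over both $Z_1$ and $Z_2$. The kernel $\bb$ of $J'\to\rr$ is an ideal of $E'$ containing $eJ_2e$, and $B=E'/\bb$ is an extension
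\[
0\to\rr\to B\to Z\to0,\qquad \rr^2=0.
\]
We shall construct a triangular family over $F$.

An element of $E'$ lies in $\bb$ as soon as it kills one chosen non-zero element of $eY'$ and chosen lifts of a $k(z)$-basis of $eY''$. So $\bb$ contains the annihilator of a finite subset of $G/\m^jG$. For a pro-free $R_Z$-module $N$ put $G(N)=G\otimes_{R_Z}N$, taking bases componentwise if $Z$ is a product. The matrix of a $\Lambda$-homomorphism $G(N)\to G(N')$ is then column finite modulo $\bb$. Reduction modulo $\bb$ gives maps, compatible with composition,
\[
\Theta:\Hom_\Lambda(G(N),G(N'))\longrightarrow\Hom_{B^{\mathrm{op}}}(N\otimes_{R_Z}B,\,N'\otimes_{R_Z}B).
\]
Further reduction modulo $\rr$ sends $f$ to a $Z$-linear map $\omega(f):\ov N\to\ov{N'}$. The matrices with entries in $\rr$ form the subgroup $\Hom_Z(\ov N,\ov{N'}\otimes_Z\rr)$.

\smallskip
\textit{Step 2: Jordan blocks.}
For $i=1,2$, let $O_i=F\otimes_kZ_i$ and let $\mathfrak n_i$ be the kernel of the multiplication $O_i\to F$. Identify the completion of $O_i$ at $\mathfrak n_i$ with $F[\![t]\!]$. By Lemma \ref{lem:smooth}(1), lift $Z_i\to F[\![t]\!]$ to $\gamma_i:R_{Z_i}\to R_F[\![t]\!]$. If the labels coincide and $\mathfrak n_1=\mathfrak n_2$, make the same choices for both. Put
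\[
(u_1,\dots,u_5)=(8,10,2,4,6),\qquad(v_1,\dots,v_5)=(3,5,7,9,11),
\]
\[
N_1=\bigoplus_{l=1}^5R_F[t]/(t^{u_l}),\qquad N_2=\bigoplus_{l=1}^5R_F[t]/(t^{v_l}),\qquad N=N_1\oplus N_2,
\]
where $R_{Z_i}$ acts on $N_i$ through $\gamma_i$. The module $N_i$ is free of finite rank over both $R_F$ and $R_{Z_i}$, and $X_i=G_i(N_i)$ is an $F$-lattice.

Let $V,V'$ be pro-free $R_F$-modules. Tensor products with them are taken over $R_F$, or over $F$ after reduction. An $F\otimes_kZ$-linear map $\ov N\otimes\ov V\to\ov N\otimes\ov{V'}$ is $F[t]$-linear. It preserves the two summands, unless the labels coincide and $\mathfrak n_1=\mathfrak n_2$. Its component from a block of size $s$ to a block of size $s'$ is a polynomial in $t$ with coefficients in $\Hom_F(\ov V,\ov{V'})$, divisible by $t^{s'-s}$ when $s'>s$. This has two consequences.
\begin{enumerate}[label=(\roman*)]
\item The map lifts to an $R_F\otimes_RR_Z$-linear map $N\otimes V\to N\otimes V'$, by lifting the coefficients.
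\item Order the monomial basis of $\ov N$ by decreasing exponent of $t$, and for equal exponents by increasing block size. As the ten sizes are distinct, the map is upper triangular in this basis. Its diagonal entries are the constant terms of its ten diagonal components.
\end{enumerate}

\smallskip
\textit{Step 3: a matrix problem.}
Consider the $F$-bimodule
\[
U(V,V')=\Hom_{Z_1}\bigl(\ov{N_1}\otimes\ov V,\ (\ov{N_2}\otimes\ov{V'})\otimes_{Z_2}\rr\bigr),
\]
where $F$ acts through $\ov{N_1}$ and $\ov{N_2}$. Since $Z_1$ is a field, the $k$-derivations $F\to U(V,V')$ modulo inner derivations form the group
\begin{equation}\label{eq:ext}
\Ext^1_{O_1}\bigl(\ov{N_1}\otimes\ov V,\ (\ov{N_2}\otimes\ov{V'})\otimes_{O_2}(F\otimes_kF)\bigr).
\end{equation}
The quotient of $F\otimes_kF$ by the square of the diagonal ideal is the ring $F[\varepsilon]$ of dual numbers. Each map $O_i\to F[\varepsilon]$ factors through $F[t]/(t^2)$ and sends $t$ into $F\varepsilon$. Replace $F\otimes_kF$ by $F[\varepsilon]$ in \eqref{eq:ext}, and use the resolution of $\ov{N_1}$ over $F[\![t]\!]$ given by $\operatorname{diag}(t^{u_l})$. Since all sizes are at least two, we obtain a map from \eqref{eq:ext} to
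\[
\Mat_5\bigl(\Hom_F(\ov V,\ov{V'})[\varepsilon]\bigr).
\]
It is surjective because $O_1$ is hereditary. We call the image of a derivation its \textit{symbol}.

Composing a derivation with an $O_2$-linear map on the side of $N_2$ multiplies the symbol on the left by a matrix $A$. Composing with an $O_1$-linear map on the side of $N_1$ multiplies it on the right by a matrix $C$. If the latter map has components $c_{il}$, then $C$ is the image of its lift $(t^{u_l-u_i}c_{il})$ to the resolution. Distinct sizes within each list differ by at least two, so
\begin{equation}\label{eq:zeros}
A_{il}=0\ \text{ if }i>l,\qquad C_{il}=0\ \text{ if }u_i<u_l.
\end{equation}
In both cases, the constant terms on the diagonal are those of the given map.

Now let $V,V'$ be $R_F\ab$-modules, and put
\[
\Xi=1+\varepsilon\,(E_{31}+E_{32}+E_{41}+E_{51}+aE_{42}+bE_{52}).
\]
We claim:
\begin{enumerate}[label=(\roman*),start=3]
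\item If $A$ and $C$ satisfy \eqref{eq:zeros} and $A\Xi=\Xi C$, then the constant terms of all their diagonal entries are equal to one $F\ab$-linear map $\ov V\to\ov{V'}$.
\end{enumerate}
Write $A=A^0+\varepsilon A^1$, and similarly for $C$ and $\Xi$. Then $A^0=C^0$. By \eqref{eq:zeros}, the off-diagonal entries of this matrix vanish outside the positions $(i,l)$ with $i\le2$ and $l\geq3$. At a position $(i,l)$ with $i\geq3$ and $l\le2$, both $A^1$ and $C^1$ vanish. The coefficient of $\varepsilon$ in the equation at such a position is therefore
\[
A^0_{ii}\,\Xi^1_{il}=\Xi^1_{il}\,A^0_{ll}.
\]
The four entries of $\Xi^1$ equal to $1$ show that all $A_{ii}^0$ agree. The other two show that they commute with $a$ and $b$. This proves (iii).

\smallskip
\textit{Step 4: the family.}
Write $\Xi=\Xi_0+\Xi_1a+\Xi_2b$ with $\Xi_\nu\in\Mat_5(F[\varepsilon])$. Choose derivations $F\to U(R_F,R_F)$ with symbols $\Xi_\nu$. The homomorphisms $X_1\to X_2$ with entries in $J'$ form an $R_F$-bimodule which $\Theta$ maps onto $U(R_F,R_F)$. Filter it by the ideals $J'\supseteq\bb\supseteq eJ_2e\supseteq eJ_3e\supseteq\cdots$. By Lemma \ref{lem:lift}(2), our derivations lift to $R$-derivations
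\[
\delta_\nu:R_F\to\Hom_\Lambda(X_1,X_2)\qquad(\nu=0,1,2),
\]
whose values have entries in $J'$.

A composition series of the $E'$-module $\ov G$ has factors of dimension one over $Z_1$ or $Z_2$. It induces a filtration of $\ov{X_1}\oplus\ov{X_2}=\ov G\otimes_Z\ov N$, which maps with entries in $J'$ strictly lower. Refine this filtration by the ordered monomial basis in (ii). Choose an $R_F$-basis of $X_1\oplus X_2$, consisting of elements of $X_1$ and of $X_2$, whose reduction is adapted to the filtration and gives the monomial basis on each factor.

Let $w_1,w_2,\dots$ be the basis elements in $X_1$, and define $R$-linear maps $h_\nu:X_1\to X_2$ by
\[
h_\nu\Bigl(\sum_ir_iw_i\Bigr)=\sum_i\delta_\nu(r_i)(w_i).
\]
Modulo $\m$ they strictly lower the filtration induced from $\ov G$. The Leibniz rule gives $h_\nu r-rh_\nu=\delta_\nu(r)$ for $r\in R_F$. Let $\rho_i$ denote the action of $\Lambda$ on $X_i$. Since $\delta_\nu(r)$ is $\Lambda$-linear, the maps $c_\nu(\lambda)=\rho_2(\lambda)h_\nu-h_\nu\rho_1(\lambda)$ are $R_F$-linear. Hence
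\[
\rho=\begin{pmatrix}\rho_1&0\\c_0+c_1a+c_2b&\rho_2\end{pmatrix}
\]
is, in the chosen basis, a homomorphism from $\Lambda$ to a matrix ring over $R_F\ab$.

\smallskip
\textit{Step 5: the family is triangular.}
Let $V$ be an $R_F\ab$-module which is pro-free over $R_F$. Choose a topological basis of $V$, and let $h_\nu$ and $\delta_\nu(r)$ act diagonally on $X_1\otimes V$. Put $h_V=h_0+ah_1+bh_2$ and $\delta_V=\delta_0+a\delta_1+b\delta_2$. Then
\[
\begin{pmatrix}1&0\\h_V&1\end{pmatrix}:X(V)\longrightarrow G(N\otimes V)
\]
is an isomorphism of $\Lambda$-modules. It carries the action of $r\in R_F$ to $r+\delta_V(r)$. Modulo $\m$, it preserves the filtration induced from $\ov G$ and is the identity on its factors. The derivation $\Theta\delta_V$ has symbol $\Xi$.

Under these isomorphisms, a $\Lambda_F$-homomorphism $X(V)\to X(V')$ becomes a $\Lambda$-homomorphism $f:G(N\otimes V)\to G(N\otimes V')$ with
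\begin{equation}\label{eq:commute}
f\circ(r+\delta_V(r))=(r+\delta_{V'}(r))\circ f\qquad(r\in R_F).
\end{equation}
Reducing modulo $J'$, we see that $\omega=\omega(f)$ is $F\otimes_kZ$-linear. Let $\widetilde\omega$ be a lift as in (i). Then $\Theta(f)=\widetilde\omega\otimes1+g$, where $g$ has entries in $\rr$. Since $\widetilde\omega$ commutes with $R_F$ and $\rr^2=0$, equation \eqref{eq:commute} gives
\[
\omega\circ\Theta\delta_V(r)-\Theta\delta_{V'}(r)\circ\omega=rg-gr.
\]
Take the component from $N_1$ to $N_2$. It says that $\omega_{22}\circ\Theta\delta_V$ and $\Theta\delta_{V'}\circ\omega_{11}$ differ by an inner derivation. Their symbols therefore satisfy $A\Xi=\Xi C$.

By (ii) and (iii), $\omega$ is upper triangular, with all diagonal entries equal to one $F\ab$-linear map. Finally, the reduction of $f$ modulo $\m$ preserves the filtration induced from $\ov G$, and acts on each factor through $\omega$. So $\rho$ is a triangular family.
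\end{proof}

\section{The Dichotomy}\label{sec:main}

\begin{assumption}
In Sections \ref{subsec:one} and \ref{subsec:algebraic}, we assume that $\Lambda$ has no triangular family. By Proposition \ref{prop:descent}, the same holds for each $R_L$-order $\Lambda_L$.
\end{assumption}

\subsection{Lattices over Finitely Generated Fields}\label{subsec:one}
We first exclude two independent parameters. The idea is to keep one parameter and make the other infinitesimal.

\begin{proposition}\label{prop:narrow}
If $K$ is finitely generated over $k$, then every $K$-lattice $M$ is narrow.
\end{proposition}
\begin{proof}
Suppose not. By Lemma \ref{lem:narrow}(1), some composition factor $S$ of $\ov M$ has commuting $E$-endomorphisms $z_1,z_2$ which are algebraically independent over $k$. Let $r=\dim_KS$. Over a finite extension $K'$ of $K$ they are simultaneously triangular, with pairs of diagonal entries $(\alpha_i,\beta_i)$. Each pair is algebraically independent over $k$, because every non-zero polynomial in $z_1,z_2$ over $k$ is invertible.

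In an algebraic closure $\Omega$ of $K'$, there is an algebraically closed subfield $k'\supseteq k$ which contains no $\alpha_i$ and over which $\Omega$ has transcendence degree one. To find it, start with $k'=k$. As long as there are $u,v\in\Omega$ algebraically independent over $k'$, the algebraic closures of the fields $k'(u+\lambda v)$, for $\lambda\in k$, intersect pairwise in $k'$. So one of them contains no $\alpha_i$, and we replace $k'$ by it.

The compositum $F=k'K'$ is a curve field over $k'$. Hence there is a non-zero polynomial $h\in k'[T_1,T_2]$ vanishing at all $(\alpha_i,\beta_i)$. On the other hand, $h(1\otimes\alpha_1,1\otimes\beta_1)$ is a non-zero element of $F\otimes_kK'$. This ring is a regular noetherian domain, so it embeds in its completion $F[\![y_1,\dots,y_s]\!]$ at the kernel of the multiplication map to $F$. Substituting suitable positive powers of one variable $y$ for the $y_l$, we obtain a $k$-algebra homomorphism $\theta:K'\to F[\![y]\!]$ which lifts the inclusion $K'\subseteq F$ and satisfies $h(\theta\alpha_1,\theta\beta_1)\neq0$. Thus the endomorphism $\nu=h(z_1,z_2)$ of $S\otimes_{K,\theta}F[\![y]\!]$ is nilpotent modulo $y$, but is not nilpotent.

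Lift $\theta|_K$ to $R_K\to R_F[\![y]\!]$, where $R_F=(R_{k'})_F$. For $m\geq1$, consider the $F$-lattice $M_m=M(R_F[y]/(y^m))$ over the order $\Lambda_{k'}$, and let $E_m=\End_{\Lambda_{k'}}(M_m)$. By \eqref{eq:induced},
\[
Y_m=S\otimes_{K,\theta}F[y]/(y^m)
\]
is a subquotient of the $E_m$-module $\ov{M_m}$, and $z_1$ and $\nu$ are $E_m$-endomorphisms of it. The lattice $M_m$ is narrow over $k'$ by Lemma \ref{lem:narrow}(1), and $z_1$ has no eigenvalue in $k'$. By Theorem \ref{thm:criterion} for $\Lambda_{k'}$, the module $Y_m$ is semisimple.

Since $R_F[y]$ acts through $E_m$, a decomposition of $Y_m$ into simple $E_m$-modules is a decomposition of a free $F[y]/(y^m)$-module of rank $r$. So $Y_m$ has length at most $r$ over $E_m$, and its nilpotent endomorphism $\nu$ satisfies $\nu^r=0$. This holds for all $m$, contradicting the choice of $\theta$.
\end{proof}

We say that an $L$-lattice is \textit{defined over} an algebraically closed intermediate field $L_1$ if it is isomorphic to $M_1\otimes_{R_{L_1}}R_L$ for some $L_1$-lattice $M_1$.

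\begin{theorem}\label{thm:one}
Let $K$ be finitely generated over $k$, let $M_0$ be a $K$-lattice, and let $R_K\to R_L$ be an $R$-algebra homomorphism. Then $M=M_0(R_L)$ is a direct sum of $L$-lattices, each defined over an algebraically closed subfield of transcendence degree at most one over $k$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:narrow} and Lemma \ref{lem:narrow}(2), $M$ is narrow. We use the notation of Section \ref{subsec:end} for $M$. Fix $i$, and put
\[
T=R_L\otimes_RR_{Z_i},\qquad O=\ov T=L\otimes_kZ_i,\qquad H=Ee_i=\Hom_\Lambda(G_i,M).
\]
Choose $0\neq s_i\in e_iS_i$. The map $\pi:H\to S_i$, $f\mapsto fs_i$, is $T$-linear and surjective, with kernel $Je_i=JH$.

We first choose a $T$-module $\widetilde S_i$, free of finite rank over $R_L$, whose reduction is $S_i$. If $Z_i=k$, take a free $R_L$-module. Otherwise $S_i$ is a direct sum of modules $O/\mathfrak n^m$, where $\mathfrak n$ corresponds to an embedding $Z_i\to L$. Let $L_1\subseteq L$ be the algebraic closure of its image. Then $O/\mathfrak n^m$ is obtained by extension of scalars from a homomorphism $Z_i\to L_1[t]/(t^m)$. Lift this to $R_{Z_i}\to R_{L_1}[t]/(t^m)$, extend scalars to $R_L$, and take the direct sum. In either case $G_i(\widetilde S_i)$ is a direct sum of $L$-lattices of the required kind.

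We claim that the projection $\widetilde S_i\to S_i$ lifts along $\pi$ to a $T$-linear map $\sigma_i:\widetilde S_i\to H$. This is clear if $Z_i=k$, so assume $Z_i\neq k$. Let $I$ be the injective hull of the $R_L$-module $L$, and let $H^\vee$ be the $T$-module of continuous $R_L$-linear maps from $H$ to the discrete module $I$. Since $H$ is the inverse limit of its discrete quotients of finite length, Matlis duality gives $H=\Hom_{R_L}(H^\vee,I)$. The map $\pi$ gives an inclusion $S_i^\vee\subseteq H^\vee$.

Let $P\subseteq H^\vee$ be a $T$-submodule of finite length over $R_L$. By continuity, $P$ vanishes on
\[
H_0=\{f\in H\mid f(g_1),\dots,f(g_r)\in\m^jM\}
\]
for some $g_1,\dots,g_r\in G_i$ and some $j$. It therefore vanishes on $H_0R_{Z_i}$. The $E$-module $H/H_0R_{Z_i}$ is a subquotient of $(M/\m^jM)^r$, and $R_{Z_i}$ acts on it by $E$-endomorphisms. Apply Theorem \ref{thm:criterion} to an element $z\in R_{Z_i}$ whose residue is not in $k$. It shows that this module is semisimple. Hence $P$ vanishes on $JH=\Ker\pi$, that is, $P\subseteq S_i^\vee$.

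Thus $C=H^\vee/S_i^\vee$ has no non-zero $T$-submodule of finite length over $R_L$. Let $C_j\subseteq C$ be the annihilator of $\m^j$, so that $C=\bigcup_jC_j$. The $O$-module $C_1$ is torsion-free. Each $C_{j+1}/C_j$ embeds in a sum of copies of $C_1$, so it is torsion-free, and hence flat over $O$. As $T$ and $\widetilde S_i$ are flat over $R$, we get
\[
\Tor_1^T(C_{j+1}/C_j,\widetilde S_i)=\Tor_1^O(C_{j+1}/C_j,S_i)=0.
\]
So $\Tor_1^T(C,\widetilde S_i)=0$, and $S_i^\vee\otimes_T\widetilde S_i\to H^\vee\otimes_T\widetilde S_i$ is injective. Applying $\Hom_{R_L}(-,I)$ shows that $\Hom_T(\widetilde S_i,H)\to\Hom_T(\widetilde S_i,S_i)$ is surjective. This proves the claim.

The maps $g\otimes s\mapsto\sigma_i(s)(g)$ now give a homomorphism of $L$-lattices
\[
\bigoplus_iG_i(\widetilde S_i)\longrightarrow M.
\]
Let $(\ov M_l)_l$ be a composition series of $\ov M$ over $E$. Modulo $\m$, our map sends $\bigoplus_ie_i\ov M_l\otimes_{Z_i}S_i$ into $\ov M_l$. On a factor of type $S_i$ it induces the isomorphism $e_iS_i\otimes_{Z_i}S_i\to S_i$, $s_i\otimes s\mapsto s$. So it is an isomorphism.
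\end{proof}

\subsection{Algebraicity of Lattices}\label{subsec:algebraic}
A lattice is given by power series, whose coefficients need not lie in a finitely generated field. For isolated singularities one can truncate these series by Maranda's theorem. In general, a lattice is not determined by any truncation. We show that under our assumption it is so determined within a suitable smooth family.

\begin{theorem}\label{thm:algebraic}
Let $R_0\to R$ be a regular homomorphism of noetherian rings, and suppose that $\Lambda=\Lambda_0\otimes_{R_0}R$ with $\Lambda_0$ free of finite rank over $R_0$. For every $L$-lattice $M$ of rank $n$, there are a smooth $R_0$-algebra $S$, homomorphisms of $R_0$-algebras $\Lambda_0\to\Mat_n(S)$ and $\sigma:S\to R_L$, and an integer $N$ with the following property. Every $R_0$-algebra homomorphism $\sigma':S\to R_L$ congruent to $\sigma$ modulo $\m^N$ defines an $L$-lattice $M_{\sigma'}$ isomorphic to $M$.
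\end{theorem}
\begin{proof}
Since $R_0\to R_L$ is regular, we may replace $R$ by $R_L$ and assume $L=k$. Let $M$ be given by $\rho:\Lambda_0\to\Mat_n(R)$. For a basis $(\lambda_i)$ of $\Lambda_0$, let $\partial_\rho$ be the linear map $f\mapsto(\rho(\lambda_i)f-f\rho(\lambda_i))_i$ on $\Mat_n(R)$. Choose a map $\eta$ from a free module of finite rank onto $\Ker\partial_\rho$. The pair $(\rho,\eta)$ solves the finite system of equations which says that $\rho$ is a homomorphism and $\partial_\rho\eta=0$. Lemma \ref{lem:smooth}(2) gives $S$ and $\sigma$, with $M_\sigma=M$.

Let $c$ be given by Lemma \ref{lem:perturb}, and let $N>c$. Suppose that $\sigma'\equiv\sigma$ modulo $\m^N$, over any algebraically closed extension of $k$. Then for every $j$ the cokernels, and hence the kernels, of the two maps $\partial$ modulo $\m^j$ have the same length. These kernels are the endomorphism rings. So the orbit of $M_{\sigma'}$ in $\Rep_j$ has the same dimension $o_j$ as that of $M$.

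The completion of $S\otimes_{R_0}R$ along $\sigma$ is a power series ring $R[\![y_1,\dots,y_s]\!]$. The maps $\sigma'$ correspond to the substitutions of elements of $\m^N$ for the $y_l$. For $j\geq N$, these are given modulo $\m^j$ by
\begin{equation}\label{eq:coordinates}
y_l=\sum_\mu[u_{l,\mu}]\,\mu,
\end{equation}
where $\mu$ runs over the monomials in $x_1,\dots,x_d$ with $N\le\deg\mu<j$, and $u=(u_{l,\mu})$ runs over an affine space. So the union $\mathcal Y_{N,j}\subseteq\Rep_j$ of the orbits of all these $M_{\sigma'}$ is an irreducible constructible set. Put $e(N,j)=\dim\mathcal Y_{N,j}-o_j\geq0$.

We claim that $e(N,j)\le n$. Take the $u_{l,\mu}$ to be indeterminates and let $K=k(u)$. As $R_K$ we may take the completion of $R[u]$ localized at $\m R[u]$. Map it to $R_\Omega$, where $\Omega$ is an algebraic closure of $K$, by $u_{l,\mu}\mapsto[u_{l,\mu}]$. Then \eqref{eq:coordinates} defines an $\Omega$-lattice which comes from a $K$-lattice. It has at most $n$ non-zero summands, so by Theorem \ref{thm:one} it is defined over a field of transcendence degree at most $n$. A model over this field gives a point of $\Rep_j$, with orbit dimension $o_j$, whose closure $\mathcal C$ has dimension at most $n$. Now $\mathcal Y_{N,j}$ lies in the closure of $\mathbf G_j\mathcal C$, which has dimension at most $n+o_j$. This proves the claim.

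The integers $e(N)=\limsup_je(N,j)$ are non-increasing in $N$. Choose $N_0>c$ such that they are constant for $N\geq N_0$. For each $N\geq N_0$ there is $j\geq N$ with
\[
e(N,j)=e(N)=e(N_0)\geq e(N_0,j).
\]
Then $\mathcal Y_{N,j}$ is dense in $\mathcal Y_{N_0,j}$. Reducing modulo $\m^N$, we find that the orbit of $M$ is dense in $\mathcal Y_{N_0,N}$. All orbits in this set have the same dimension, so it consists of this single orbit.

Therefore, if $\sigma'\equiv\sigma$ modulo $\m^{N_0}$, then $M_{\sigma'}$ and $M$ are isomorphic modulo every power of $\m$. By the Artin--Rees lemma, a homomorphism between them modulo a high power of $\m$ agrees modulo $\m$ with a true homomorphism. Hence $M_{\sigma'}\simeq M$.
\end{proof}

\subsection{Proof of the Main Results}
We now drop the standing assumption.

\begin{theorem}\label{thm:main}
For an $R$-order $\Lambda$, the following statements are equivalent.
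\begin{enumerate}
\item $\Lambda$ is tame.
\item For every $L$, each indecomposable $L$-lattice is defined over an algebraically closed subfield of transcendence degree at most one over $k$.
\item $\Lambda$ is not wild.
\item $\Lambda$ has no triangular family.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) $\Rightarrow$ (2) is clear, and (3) $\Rightarrow$ (4) is Proposition \ref{prop:wild}.

(2) $\Rightarrow$ (3): Suppose that $\Lambda$ is wild. Choose $L$ containing elements $\alpha,\beta$ which are algebraically independent over $k$. Let $V=W_L$, with $a$ and $b$ acting as $[\alpha]$ and $[\beta]$. Then $\mathbb X(V)$ is indecomposable, so it is defined over a subfield $L_1$ of transcendence degree at most one. Its isomorphism class is thus fixed by all automorphisms of $L$ over $L_1$. One of these moves $(\alpha,\beta)$, which contradicts the definition of wildness.

(4) $\Rightarrow$ (1): We first reduce to a countable residue field. By the L\"owenheim--Skolem theorem, the pair of rings $(R,W)$ has a countable elementary substructure $(R_0,W_0)$ such that $R_0$ contains the $x_i$ and the structure constants of $\Lambda$. These constants define an $R_0$-algebra $\Lambda_0$.

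Every finitely generated ideal $\mathfrak a$ of $R_0$ satisfies $\mathfrak aR\cap R_0=\mathfrak a$, so $R_0$ is noetherian. It is local, with maximal ideal $(x_1,\dots,x_d)$ and algebraically closed residue field $k_0$. Its associated graded ring is a polynomial ring over $k_0$. So $R_0$ is regular of dimension $d$, and its completion $\widehat R_0$ is a subring of $R$. The natural map $(\widehat R_0)_k\to R$ is a surjection of regular local rings of the same dimension, hence an isomorphism.

As $R_0$ is an elementary subring of $R$, any solution in $\widehat R_0$ of finitely many polynomial equations over $R_0$ can be approximated by solutions in $R_0$. A noetherian local ring with this property is excellent \cite{Rot}. So $R_0\to\widehat R_0$ is regular. The order $\Lambda_0\otimes\widehat R_0$ has no triangular family. If it is tame, then so is $\Lambda$, by extending the parameter curves from $k_0$ to $k$. We may therefore assume that $R=\widehat R_0$ and $k=k_0$.

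Let $M$ be an indecomposable $L$-lattice, and take $S,\sigma,N$ as in Theorem \ref{thm:algebraic}. Modulo $\m^N$, the images of finitely many generators of $S$ are $R$-linear combinations of finitely many elements $[\alpha]$. Let $K\subseteq L$ be generated over $k$ by these $\alpha$, or in mixed characteristic by their $p^N$-th roots. Choose a homomorphism $W_K\to W_L$ lifting the inclusion. In mixed characteristic, the $p^N$-th power of any lift of $\alpha^{1/p^N}$ is congruent to $[\alpha]$ modulo $p^N$. So in both cases $\sigma$ modulo $\m^N$ has values in the subring $R_K/\m^NR_K$. By smoothness it lifts to $S\to R_K$. Thus $M$ comes from a $K$-lattice. By Theorem \ref{thm:one}, it is defined over $k$ or over a copy of a fixed algebraic closure $\Omega$ of $k(t)$.

Apply Theorem \ref{thm:algebraic} again, now to lattices over $k$ and over $\Omega$. Such a lattice is determined by $S$, the homomorphism $\Lambda_0\to\Mat_n(S)$, the integer $N$, and $\sigma$ modulo $\m^N$. There are only countably many such data, hence only countably many such lattices up to isomorphism.

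A lattice over $k$ is a family over a point. For a lattice over $\Omega$, the map $\sigma$ modulo $\m^N$ has values in $R_O/\m^NR_O$ for some smooth affine curve $O\subseteq\Omega$. It lifts to $S\to R_O$, which gives a one-parameter family whose fibre at $O\subseteq\Omega$ is the given lattice. These countably many families show that $\Lambda$ is tame.
\end{proof}

\begin{theorem}\label{thm:isolated}
If $\Lambda$ is a tame isolated singularity, then the set of families in Definition \ref{def:main} can be chosen with finitely many members of each rank.
\end{theorem}
\begin{proof}
Each family constructed above is obtained by base change from a module over a smooth $R$-algebra. Fix $n$, and let $\mathcal F$ be a finite sequence of these families with total rank $n$. Call a direct sum of one fibre from each member an \textit{$\mathcal F$-lattice}. Apply Lemma \ref{lem:Maranda} over the tensor product of the smooth algebras. It gives $j=j(\mathcal F)$ such that a lattice which is isomorphic to an $\mathcal F$-lattice modulo $\m^j$ is isomorphic to that lattice.

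The orbits of the $\mathcal F$-lattices form a subset of $\Rep_j$ which is the image of the product of $\mathbf G_j$ with the parameter varieties. It is constructible by Chevalley's theorem. So its inverse image in the affine scheme $\Rep_\infty=\varprojlim_j\Rep_j$ is constructible.

The $L$-points of $\Rep_\infty$ are the $L$-lattices of rank $n$ with a basis. Since $\Lambda$ is tame, our constructible sets cover $\Rep_\infty$ as $\mathcal F$ varies. An affine scheme is compact in the constructible topology, so finitely many $\mathcal F$ suffice. An indecomposable lattice of rank $n$ is then a fibre of one of the finitely many families of rank $n$ occurring in them.
\end{proof}

\begin{remark}
For an isolated singularity, the two alternatives already exclude each other for $L=k$, if finitely many families of each rank are required. Indeed, a wild order has a family of pairwise non-isomorphic indecomposables over the affine plane. By Lemma \ref{lem:Maranda}, they remain pairwise non-isomorphic modulo a fixed power of $\m$. Isomorphism modulo this power is a constructible relation, so finitely many curves cannot cover them.
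\end{remark}

\begin{corollary}\label{cor:algebraic}
Let $R_0$ be an excellent henselian local ring with completion $R$, and let $\Lambda_0$ be an $R_0$-algebra which is free of finite rank. If $\Lambda=\Lambda_0\otimes_{R_0}R$ is tame, then every $M\in\CM\Lambda$ is the completion of a $\Lambda_0$-module which is free of finite rank over $R_0$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, we can apply Theorem \ref{thm:algebraic} to $M$. Since $R_0$ is henselian and $S$ is smooth, the reduction of $\sigma$ modulo $\m^N$ lifts to a homomorphism $S\to R_0$.
\end{proof}

\section{Examples}\label{sec:examples}

In this section, $R$ is a complete discrete valuation ring of any characteristic with uniformizer $\pi$. We put $K=k(t)$ and choose a lift $\tilde t\in R_K$ of $t$. The first two examples show how Theorem \ref{thm:criterion} distinguishes a parameter in $k$ from a parameter in $R$. The third shows that Theorem \ref{thm:isolated} needs its hypothesis.

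\begin{example}
Let $\Lambda\subseteq R^4$ consist of the quadruples whose entries are congruent modulo $\pi$. This is a B\"ackstr\"om order whose associated hereditary algebra has type $\widetilde D_4$; see \cite{RR,Wei}. Let $M\subseteq R_K^4$ be the inverse image of
\[
\{(u,v,u+v,u+tv)\mid u,v\in K\}\subseteq K^4.
\]
Then $E=\End_\Lambda(M)$ consists of the quadruples in $\End_R(R_K)^4$ whose reductions modulo $\pi$ are equal and $K$-linear. Thus $E/J=K$, and $M$ is narrow. The radical $J=\pi\End_R(R_K)^4$ does not commute with $\tilde t$, so $\tilde t$ is not an $E$-endomorphism of $M$. The parameter is visible only modulo $\pi$.
\end{example}

\begin{example}
Let $\Lambda$ be the path algebra of the Kronecker quiver over $R$. Let $M$ be the representation $R_K\rightrightarrows R_K$ given by $1$ and $\tilde t$. An $R$-linear map which commutes with $\tilde t$ is $R_K$-linear, so $E=R_K$. The $E$-module $M/\pi^2M$ is not semisimple and has the endomorphism $z=\tilde t$. By Theorem \ref{thm:criterion} and Proposition \ref{prop:wild}, $\Lambda$ is wild, although both its special fibre and its generic fibre are tame hereditary algebras. For $R=W(k)$, the ring $B$ in the proof of Theorem \ref{thm:criterion} is $R_K/p^2R_K$, which contains no field.
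\end{example}

\begin{example}\label{ex:countable}
Let $\Lambda$ be the ring of triangular $2\times2$ matrices over $R$. This is not an isolated singularity. By the Smith normal form, its indecomposable lattices are
\[
R\to0,\qquad0\to R,\qquad R\xrightarrow{\pi^i}R\quad(i\geq0),
\]
and the same list holds over every $R_L$. So $\Lambda$ is tame. In a one-parameter family of rank two, the loci where the map vanishes modulo $\pi^i$ form a descending chain of closed subsets of the curve. This chain is eventually constant, so only finitely many exponents $i$ occur among the fibres. Hence infinitely many families of rank two are needed.
\end{example}

\end{document}
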